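\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}
\newtheorem{ob}{Observation}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\vol}{\operatorname{vol}}

\title{The Logarithmic Factor in Simplex Range Searching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In simplex range searching, $n$ weighted points in $\R^d$ are preprocessed so that the total weight
inside a query simplex can be computed quickly. Partition trees do this with linear storage and
$O(n^{1-1/d})$ semigroup operations per query. In 1989, Chazelle proved that with storage $m$ a query
needs $\Omega(n/\sqrt m)$ operations in the plane and $\Omega(n/(m^{1/d}\log n))$ operations for
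$d\ge3$, even when the points are random. The factor $\log n$ has been regarded as an artifact of the proof.

We prove a lower bound of $\Omega(n/(m^{1/d}\ell))$, where $\ell=\log(4m/n)$. For linear storage this
is $\Omega(n^{1-1/d})$, so partition trees are optimal in the semigroup model in every dimension. This
confirms a conjecture of Matou\v{s}ek and answers a question of Afshani and Cheng.

We also prove that on random points the remaining logarithm cannot be removed. For $d\ge3$ and
$n\le m\le n^{d-\varepsilon}$, storage $O(m)$ suffices to beat $n/m^{1/d}$ by a factor of
$\ell^{1-o(1)}$ for idempotent semigroups, and by a factor of $\ell^{1/2-o(1)}$ for all commutative
semigroups.
\end{abstract}

\section{Introduction}
This paper is about the gap between the upper and lower bounds for simplex range searching in three or
more dimensions. In short, we close the gap for data structures of linear size. We also show that for
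larger structures the expected bound is false on the random inputs used in the classical lower bound.

The input is a set $P$ of $n$ points in $\R^d$, for a constant $d$, with weights from a commutative
semigroup. A query is a simplex $\sigma$, and the answer is the sum of the weights of $P\cap\sigma$.
Every polyhedral query of constant complexity reduces to this one, and many geometric algorithms use it
as a subroutine; see the survey~\cite{AE}.

\subparagraph{The upper bounds.}
Work on spanning trees of low crossing number and on simplicial partitions~\cite{CW,CSW,Mat92} led to
Matou\v{s}ek's structure with $O(n)$ storage and $O(n^{1-1/d})$ query time~\cite{Mat93}. Chan~\cite{Chan}
later obtained the same bounds with a simpler partition tree. With storage $m$ between $n$ and $n^d$,
the query time drops to $n/m^{1/d}$ times a polylogarithmic factor~\cite{Mat93}.

\subparagraph{The lower bounds.}
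Chazelle~\cite{Ch89} showed that in the semigroup arithmetic model the query time is
$\Omega(n/\sqrt m)$ for $d=2$ and
\begin{equation}\label{eq:old}
  \Omega\left(\frac{n}{m^{1/d}\log n}\right)
\end{equation}
for $d\ge3$. Both bounds hold with high probability for uniformly random points in the unit cube. Thus
the linear-size structures are optimal in the plane, and Matou\v{s}ek~\cite{Mat93} conjectured that they
are optimal in every dimension. More generally, the logarithm in \eqref{eq:old} is believed to be an
artifact; see, for example, Chan and Zheng~\cite{CZ}.

As far as we know, \eqref{eq:old} has not been improved. Arya, Mount and Xia~\cite{AMX} obtained a similar
bound for halfspace queries over integral semigroups, again with a polylogarithmic loss. Afshani and
Cheng~\cite{AC} proved the tight bound $\Omega(n^{1-1/d}+k)$ for \emph{reporting} the $k$ points in a
simplex on a pointer machine with linear space. They asked whether a tight bound for linear space can
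also be proved in the semigroup arithmetic model.

\subsection{Our Results.}
Throughout, logarithms are binary and $\ell=\log(4m/n)$.

Our first result is that, with probability $1-e^{-\Omega(n)}$ over a random point set, every structure
with storage $m\ge n$ has query time
\[
  \Omega\left(\frac{n}{m^{1/d}\,\ell}\right)
\]
(Theorem~\ref{thm:lower}). For $m=O(n)$ this is $\Omega(n^{1-1/d})$, which settles Matou\v{s}ek's
conjecture in the semigroup model and answers the question of Afshani and Cheng. For linear storage we
also give an explicit hard input, the regular grid.

Our second result is that the factor $\ell$ is essentially needed. Let $d\ge3$ and
$n\le m\le n^{d-\varepsilon}$. With high probability, a random point set has a structure with storage
$O(m)$ that answers \emph{every} simplex with
\[
  O\left(\frac{n}{m^{1/d}}\cdot\frac{\log^2\ell}{\ell}\right)
  \qquad\text{or}\qquad
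  O\left(\frac{n}{m^{1/d}}\cdot\frac{\log\ell}{\sqrt\ell}\right)
\]
operations (Theorem~\ref{thm:upper}). The first bound is for idempotent semigroups, such as
$(\R,\max)$, and the second is for all commutative semigroups. So for random points in this range, the
complexity is $\Theta(n/m^{1/d})$ if and only if $m=O(n)$. For
$n^{1+\varepsilon}\le m\le n^{d-\varepsilon}$, Chazelle's theorem on random points cannot be improved by
more than a factor $O((\log\log n)^2)$.

The second result has two limitations. It counts semigroup operations, as the lower bounds do, and not
the time needed to find the summands. It also concerns random inputs. We do not determine whether some
other point set forces $\Omega(n/m^{1/d})$ when the storage is superlinear.

\section{The Model of Computation and Known Results}
\subsection{The Arithmetic Model.}
We use the model of Fredman~\cite{Fr} and Yao~\cite{Yao}, in the combinatorial form used in~\cite{Ch89}.

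\begin{definition}
A \emph{scheme} for $P$ is a family of subsets of $P$, called \emph{generators}. Its \emph{storage} is
the number of generators. The \emph{cost} of a query $\sigma$ is the least number of sets, each a
generator or a single point, whose union is $P\cap\sigma$. The \emph{disjoint cost} is defined in the
same way, except that the sets must be pairwise disjoint.
\end{definition}

If we store the total weight of each generator, then the disjoint cost bounds the number of additions
for every commutative semigroup. The cost bounds it for every idempotent one, that is, whenever $x+x=x$
for all $x$.

Conversely, a structure in the arithmetic model stores $m$ linear forms in the weights, with
nonnegative integer coefficients. It expresses each answer as a combination of stored forms that is
valid for all weights. The semigroup is \emph{faithful} if two identically equal forms must involve the
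same variables; $(\mathbb N,+)$ and $(\R,\max)$ are examples. In that case the supports of the forms used
for $\sigma$ have union $P\cap\sigma$. Hence a lower bound on the cost of schemes holds for every
faithful semigroup.

\subsection{Known Upper Bounds.}
We need one result from the range searching literature.

\begin{fact}[Matou\v{s}ek~\cite{Mat93}]\label{fact:mat}
Every set of $n$ points in $\R^d$ has a scheme with storage $O(n)$ in which every simplex has disjoint
cost $O(n^{1-1/d})$. For $n\le m\le n^d$, it also has a scheme with storage $O(m)$ in which every simplex
has disjoint cost $O((n/m^{1/d})\log^{O(1)}n)$.
\end{fact}

\section{Preliminaries}
A \emph{random point set} consists of $n$ independent uniform points of $[0,1]^d$. ``With high
probability'' means with probability $1-o(1)$ as $n\to\infty$. Hidden constants depend only on $d$ and,
in Section~\ref{sec:upper}, on $\varepsilon$. For $x\in\R^d$ we write $x'=(x_1,\dots,x_{d-1})$, and
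$e_1,\dots,e_d$ is the standard basis. Query simplices are closed and full-dimensional, which loses no
generality because $P$ is finite.

We use three standard probabilistic tools.
\begin{enumerate}
\item[(P1)] If $Z$ is binomial or Poisson with mean at most $\mu$, then $\Pr[Z\ge y]\le e^{2\mu-y}$. This
is Markov's inequality applied to $e^Z$.
\item[(P2)] Suppose a function of $r$ independent random variables changes by at most $c$ when one
variable is changed. Then it exceeds its mean by $y$ with probability at most $\exp(-2y^2/(rc^2))$, and
the same holds for falling short of its mean by $y$~\cite{McD}.
\item[(P3)] If $X$ is a Poisson process of intensity $\mu$ on $\R^d$ and $\psi\ge0$ is measurable, then
$\E\sum_{x\in X}\psi(x,X\setminus\{x\})=\mu\int\E\,\psi(x,X)\,dx$. This is the Mecke equation~\cite{LP}.
\end{enumerate}

\subsection{The structure of the proof.}
Section~\ref{sec:lower} follows the plan of Chazelle~\cite{Ch89}. The query is a random slab of width
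$\alpha\approx m^{-1/d}$. A generator whose convex hull has large volume rarely fits in the slab, so it
contributes little unless it has unusually many points for its volume. The factor $\log n$ in
\eqref{eq:old} arises because a random set contains about $\log n$ points in a convex set of volume $1/n$.

We change this argument in two ways. First, a slab cannot exploit the thinness of a generator below scale
$\alpha$, so we measure volume after thickening by $\alpha$. A thickened set of volume about $1/n$
through a given point has only $(m/n)^{O(1)}$ essentially different shapes. Second, we delete every point
that lies in an overfull set. The union bound then runs only over the shapes through one point, and
$\log n$ becomes $\ell$.

Section~\ref{sec:upper} turns overfull sets into a resource. When $d\ge3$, a thin slab contains narrow
boxes in many directions through each point, and these boxes are almost disjoint. So a typical point lies
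in a box that has $K$ points although its expected number of points is far below one. A narrow box fits
in many slabs, so few of these exceptional boxes have to be stored. We use them for the points very close
to the boundary of the query, and conventional generators for the rest.

\section{The Lower Bound Proof}\label{sec:lower}
In this section $d\ge2$ and $m\ge n$. The parameter $\alpha\in(0,1]$ will be fixed together with the
input.

\subsection{The Queries.}
Choose $a\in[0,1]^{d-1}$ and $b\in[-d,2]$ uniformly and independently, and let
\[
  S=\{x\in\R^d:\ |x_d-\langle a,x'\rangle-b|\le\alpha\}.
\]
For $x\in[0,1]^d$ we have $x_d-\langle a,x'\rangle\in[1-d,1]$. So for every fixed $a$, the probability
that $x\in S$ is exactly
\[
  \beta=\frac{2\alpha}{d+2}.
\]

\begin{ob}\label{ob:slab}
For every such slab $S$ there is a simplex $\sigma$ with $P\cap\sigma=P\cap S$.
\end{ob}
\begin{proof}
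Widen $S$ slightly, and then tilt one bounding hyperplane by a much smaller amount. As $P$ is finite, this
gives a wedge that contains the same points of $P$. In suitable affine coordinates the wedge is
$\{y_1\ge0,\ y_2\ge0\}$. Add the constraints $y_i\ge-M$ for $i\ge3$ and $\sum_iy_i\le M$, for a large $M$.
\end{proof}

\subsection{Thickened Volume.}
\begin{definition}
For a finite nonempty $G\subset[0,1]^d$, let $V(G)$ be the maximum of $|\det(v_1,\dots,v_d)|$ over all
choices of
\[
  v_1,\dots,v_d\in\{p-q:\ p,q\in G\}\cup\{\alpha e_1,\dots,\alpha e_d\}.
\]
A maximizing tuple is a \emph{frame} of $G$. Note that $V(G)\ge\alpha^d>0$.
\end{definition}

\begin{ob}\label{ob:frame}
Let $v_1,\dots,v_d$ be a frame of $G$, and let $\Lambda=\sum_i[-1,1]v_i$, a parallelepiped of volume
$2^dV(G)$. Then
\begin{enumerate}
\item[(i)] $G\subset p+\Lambda$ for every $p\in G$;
\item[(ii)] $[-\alpha/d,\alpha/d]^d\subset\Lambda$;
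\item[(iii)] $\|v\|_\infty\le V(G)/\alpha^{d-1}$ whenever $v$ is a frame vector or a difference of two
points of $G$.
\end{enumerate}
\end{ob}
\begin{proof}
By Cramer's rule and the maximality of the frame, every vector allowed in the definition has coordinates
in $[-1,1]$ in the basis $v_1,\dots,v_d$. This gives (i). It also gives $\pm\alpha e_j\in\Lambda$, and (ii)
follows by convexity. For (iii), take the determinant of $v$ with $d-1$ of the vectors $\alpha e_j$.
\end{proof}

The next lemma is a thickened version of Chazelle's isoperimetric inequality for slabs~\cite{Ch89}.

\begin{lemma}\label{lem:iso}
$\Pr[G\subset S]\le\beta\, d(4\alpha)^d/V(G)$.
\end{lemma}
\begin{proof}
Let $v_1,\dots,v_d$ be a frame and let $D=\{u\in\R^d:|\langle u,v_i\rangle|\le2\alpha\text{ for all }i\}$.
This set is convex, contains the origin, and has volume $(4\alpha)^d/V(G)$.

If $G\subset S$, then $u=(-a,1)$ lies in $D$. Indeed, $|\langle u,p-q\rangle|\le2\alpha$ for $p,q\in S$, and
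$|\langle u,\alpha e_j\rangle|\le\alpha$ for every $j$. Let $\omega$ be the measure of the set of
$a\in[0,1]^{d-1}$ with $(-a,1)\in D$. The cone that joins these points $(-a,1)$ to the origin lies in $D$
and has volume $\omega/d$. Hence $\omega\le d(4\alpha)^d/V(G)$. Finally, for each fixed $a$, a given point
of $G$ lies in $S$ with probability $\beta$.
\end{proof}

\subsection{Sparse Sets.}
\begin{definition}
Let $A>0$ and $L\ge1$. A set $Y\subseteq P$ is \emph{$(A,L)$-sparse} if every nonempty $G\subseteq Y$
satisfies $|G|\le\max\{An\,V(G),\,L\}$.
\end{definition}

\begin{lemma}\label{lem:hard}
Suppose that $P\subset[0,1]^d$ has an $(A,L)$-sparse subset $Y$ with $|Y|\ge n/2$, and that
\begin{equation}\label{eq:alpha}
  4dAm(4\alpha)^d\le1.
\end{equation}
Then in every scheme with storage $m$, the expected cost of $S$ is at least $n\alpha/(2(d+2)L)$.
\end{lemma}
\begin{proof}
Replace every generator by its intersection with $Y$, and call the result \emph{large} if it has more than
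$L$ points. Let $t(S)$ be the cost of $S$. All sets used to answer $S$ are contained in $S$, so
\[
  |Y\cap S|\le L\,t(S)+\sum_{G\text{ large},\ G\subset S}|G|.
\]
A large $G$ has $|G|\le An\,V(G)$, so Lemma~\ref{lem:iso} gives
$|G|\Pr[G\subset S]\le An\beta d(4\alpha)^d$. There are at most $m$ large generators. Taking expectations
and using \eqref{eq:alpha}, we get $\beta n/2\le L\,\E t(S)+\beta n/4$.
\end{proof}

\subsection{The Input Construction.}
We start with the grid, which is enough for linear storage. A grid is also the input used by Afshani and
Cheng~\cite{AC}, whose argument is based on point--hyperplane incidences.

\begin{lemma}\label{lem:grid}
Let $\rho=n^{-1/d}$ be the reciprocal of an integer and let $P=\{\rho,2\rho,\dots,1\}^d$. Every scheme for
$P$ with storage $m\ge n$ has a query of cost $\Omega(n^{1-1/d}\cdot n/m)$.
\end{lemma}
\begin{proof}
Let $\alpha=\rho n/(4d\,32^dm)$, so that $\alpha\le\rho$. Let $G\subseteq P$ have at least two points, and
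let $v_1,\dots,v_d$ be its frame. The cubes of side $\rho$ centered at the points of $G$ have disjoint
interiors. By Observation~\ref{ob:frame}(i), they lie in a translate of the zonotope
\[
  \sum_i[-1,1]v_i+\sum_j[-1,1]\tfrac\rho2e_j.
\]
The volume of this zonotope is $2^d$ times the sum of the absolute determinants of the $\binom{2d}{d}$
choices of $d$ of its $2d$ defining vectors.

A determinant that uses at most $d-1$ of the vectors $\frac\rho2e_j$ is at most
$(\rho/\alpha)^{d-1}V(G)$, by the definition of $V(G)$. The remaining one is at most $\rho^d$. It obeys the
same bound, because two grid points differ by at least $\rho$ in some coordinate, and so
$V(G)\ge\rho\alpha^{d-1}$ by Observation~\ref{ob:frame}(iii). Therefore
\[
  |G|/n=|G|\rho^d\le8^d(\rho/\alpha)^{d-1}V(G).
\]
So $P$ is $(A,1)$-sparse with $A=8^d(\rho/\alpha)^{d-1}$. Our choice of $\alpha$ gives equality in
\eqref{eq:alpha}, and Lemma~\ref{lem:hard} completes the proof.
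\end{proof}

The grid contains long rows of collinear points, which is why its bound decays quickly with $m$. Random
points do better.

\begin{lemma}\label{lem:random}
Let $A=4(6^d+1)$, and choose $\alpha$ to give equality in \eqref{eq:alpha}. There is $L=O(\ell)$ such that,
with probability at least $1-e^{-n/8}$, a random point set has an $(A,L)$-sparse subset of size at least
$n/2$.
\end{lemma}
\begin{proof}
Let $\zeta=1/(n\alpha^d)=4^{d+1}dA\,m/n$. Let $k_0=\lceil c\log\zeta\rceil$ for a sufficiently large constant
$c$, and let $L=Ak_0$. Call $p\in P$ \emph{bad} if it belongs to some $G\subseteq P$ with
$|G|>A\max\{nV(G),k_0\}$. The points that are not bad form an $(A,L)$-sparse set. We claim that each point
is bad with probability at most $1/4$.

Suppose that $G$ shows $p$ to be bad, and put $k=\max\{\lceil nV(G)\rceil,k_0\}$. Then $|G|>Ak/2$ and
$V(G)\le k/n$. Take a frame $v_1,\dots,v_d$ of $G$ and its parallelepiped $\Lambda$. Round every coordinate
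of $v_i$ to the nearest multiple of $\alpha/d^2$, call the result $\bar v_i$, and let
$\bar\Lambda=\sum_i[-1,1]\bar v_i$. Observation~\ref{ob:frame}(ii) gives $v_i-\bar v_i\in\frac1{2d}\Lambda$,
and hence
\[
  \bar\Lambda\subset\tfrac32\Lambda,\qquad \Lambda\subset\bar\Lambda+\tfrac12\Lambda.
\]
Comparing support functions in the second inclusion shows that $\Lambda\subset2\bar\Lambda$. Consequently
\[
  G\subset p+2\bar\Lambda,\qquad \vol(2\bar\Lambda)\le\vol(3\Lambda)\le6^dk/n.
\]
By Observation~\ref{ob:frame}(iii), $\|v_i\|_\infty\le k\zeta\alpha$. So for each $k$, the set $\bar\Lambda$
belongs to a list of at most $(3d^2k\zeta)^{d^2}$ parallelepipeds with $\vol(2\bar\Lambda)\le6^dk/n$, and
this list does not depend on $P$.

Condition on $p$, and fix $k$ and a member $\bar\Lambda$ of the list. The number of other points in
$p+2\bar\Lambda$ is binomial with mean at most $6^dk$. By (P1), it is at least $Ak/2-1$ with probability at
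most $e^{1-2k}\le e^{-k}$. Thus
\[
  \Pr[p\text{ is bad}]\le\sum_{k\ge k_0}(3d^2k\zeta)^{d^2}e^{-k}\le\frac14
\]
when $c$ is large enough, as claimed.

The largest $(A,L)$-sparse subset therefore has expected size at least $3n/4$. Subsets of sparse sets are
sparse, so moving one point changes this size by at most one. Now apply (P2) with $y=n/4$.
\end{proof}

In Lemma~\ref{lem:random} we have $\alpha=\Theta(m^{-1/d})$. Combining it with Lemma~\ref{lem:hard},
Observation~\ref{ob:slab} and Fact~\ref{fact:mat} gives our first theorem.

\begin{theorem}\label{thm:lower}
Let $d\ge2$ be fixed and let $m\ge n$. With probability at least $1-e^{-n/8}$, a random point set in
$[0,1]^d$ is such that every scheme with storage $m$ has a simplex query of cost
\[
  \Omega\left(\frac{n}{m^{1/d}\log(4m/n)}\right).
\]
In particular, over every faithful commutative semigroup, the worst-case complexity of simplex range
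searching with linear storage in the arithmetic model is $\Theta(n^{1-1/d})$.
\end{theorem}

\section{The Upper Bound for Random Points}\label{sec:upper}
\subsection{Parameters and Assumptions.}
Fix $d\ge3$ and $0<\varepsilon\le1$, and let $n\le m\le n^{d-\varepsilon}$ with $n$ large. Put $z=m/n$ and
$T=n/m^{1/d}$. We may assume that $z$ exceeds a large constant, since otherwise Fact~\ref{fact:mat} gives the
bounds we want.

Let $\eta=\varepsilon/(20d^3)$. Since $T\ge n^{\varepsilon/d}\ge z^\eta$, there is a power of two $g$ such that
\[
  \nu=T/g^{d-1}\in[z^\eta,\,2^{d-1}z^\eta).
\]
Then $\nu\le2^{d-1}n^{\varepsilon/(20d^2)}$, and it follows that
\begin{equation}\label{eq:g}
  g\ge n^{\varepsilon/d^2}\ge\nu^{10}.
\end{equation}
We divide the unit cube into $g^d$ equal closed cubes, called \emph{cells}. Almost surely no input point lies
on the boundary of a cell. Let $B=n/g^d$ and $\delta=\nu/B$. Direct substitution gives
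\begin{equation}\label{eq:delta}
  \delta^{-d}=m/g^d=zB,\qquad \delta=(z\nu)^{-1/(d-1)}.
\end{equation}
In particular $\delta<1$ and $B\ge\nu$. By \eqref{eq:delta}, we may store $O(\delta^{-d})$ generators per
cell. The boundary of a query meets $O(g^{d-1})$ cells, so a cost of $\nu$ per cell would give the familiar
bound $O(T)$. We will reduce this to $O(\nu\log K/K)$ on average, for the following parameter $K$.

Let $s=K^{(d+1)^2}$ when we bound the cost, and $s=2^K$ when we bound the disjoint cost. In either case, $K$
is the largest integer with $(sK)^{4K}\le\nu$. As $\log\nu=\Theta(\ell)$, we get
\begin{equation}\label{eq:K}
  K=\Theta(\ell/\log\ell)\qquad\text{and}\qquad K=\Theta(\sqrt\ell)
\end{equation}
in the two cases, and $K$ exceeds a large constant. Finally, let
\[
  \lambda=\frac1s,\qquad w=\frac{\lambda}{40\nu},\qquad
  p=\frac{e^{-\lambda}\lambda^{K-1}}{(K-1)!},\qquad W=\left\lceil\frac{4\ln K}{p}\right\rceil.
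\]
Since $1/p\le e(sK)^{K-1}$, we have $2\le W\le(sK)^K$. Also $\delta\le z^{-1/d}\le\nu^{-2}\le w\le1/\nu$.
We record the consequences that we will use:
\begin{equation}\label{eq:par}
  \delta\le w,\qquad wW^3\le1/K,\qquad Ws\le\nu,\qquad Wp\le5\ln K.
\end{equation}

\subparagraph{Local coordinates.}
When we work in a cell $Q$, we translate and scale so that $Q=[0,1]^d$. One axis is declared \emph{vertical}
and renamed $x_d$, and $[0,1]^{d-1}$ is called the \emph{base}. Every construction that refers to the vertical
axis is repeated for all $d$ choices of it.

For $0<r\le d$, let $\F_r$ be the set of affine functions of $x'$ whose $d$ coefficients are multiples of
$r/d$ in $[-6d,6d]$. Then $|\F_r|=O(r^{-d})$ and $\F_{4r}\subset\F_r$ whenever $4r\le d$. We write $[f]_r$ for
the result of rounding each coefficient of $f$ to the nearest multiple of $r/d$. On the base,
$|f-[f]_r|\le r/2$. The \emph{plate} of $f\in\F_\delta$ is
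\[
  \Pi(Q,f)=\{x\in Q:\ |x_d-f(x')|\le9\delta\}.
\]

\subparagraph{Poisson points.}
Take an infinite sequence of independent uniform points. Let $P$ be its first $n$ terms, and let $X$ be an
initial segment whose length is an independent Poisson variable of mean $2n$. With high probability
$P\subseteq X$. In the local coordinates of $Q$, the set $X\cap Q$ is a Poisson process of intensity $2B$. We
extend it to a Poisson process $X_Q$ of intensity $2B$ on all of $\R^d$ by adding fresh auxiliary points
outside $Q$. The processes $X_Q$ of different cells are independent. The auxiliary points only serve to
remove boundary effects.

\subsection{Clusters.}
Fix a cell $Q$. For integers $0\le j<W$ and $|b|\le1/w+1$, define the \emph{strip}
\[
  \Sigma_{j,b}=\{x'\in\R^{d-1}:\ bw\le x_2-\tfrac jWx_1<(b+1)w,\ \ x_i\in[0,1]\text{ for }i\ne2\}.
\]
This is where we need $d\ge3$. Each strip has volume $w$. For a fixed $j$, the strips are disjoint and cover
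the base.

Replacing $x_2$ by $y=(x_2-\frac jWx_1-bw)/w$ turns $\Sigma_{j,b}$ into a unit cube. Given $f\in\F_\delta$,
write $f$ in these new coordinates and round each coefficient to the nearest multiple of $\delta/d$. The
result $\varphi$ satisfies $|f-\varphi|\le\delta/2$ on the strip. Define the \emph{box}
\[
  R(f,j,b)=\{x:\ x'\in\Sigma_{j,b},\ |x_d-\varphi(x')|\le10\delta\}.
\]
It contains the part of $\Pi(Q,f)$ that lies over the strip. Its volume is $20\delta w$, so its expected
number of points of $X_Q$ is $40\nu w=\lambda$.

\begin{ob}\label{ob:boxes}
A cell has only $O(W\delta^{-d})$ distinct boxes.
\end{ob}
\begin{proof}
In the new coordinates, the coefficient of $y$ in $f$ is $O(w)$ and the other $d-1$ coefficients are $O(1)$.
As $\delta\le w$, one strip admits $O(w\delta^{-d})$ functions $\varphi$. There are $O(W/w)$ strips.
\end{proof}

\begin{definition}
A box $R$ of $Q$ is \emph{full} if it contains exactly $K$ points of $X_Q$. In that case $X\cap Q\cap R$ is a
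\emph{cluster}. Let $c(Q,f)$ be the least number of clusters of $Q$ and single points that cover
$X\cap\Pi(Q,f)$.
\end{definition}

\begin{lemma}\label{lem:count}
With high probability, there are $O(m/s)$ clusters in total.
\end{lemma}
\begin{proof}
A box is full with probability $p\lambda/K$. By Observation~\ref{ob:boxes} and \eqref{eq:par}, the expected
number of full boxes over all cells is $O(g^d\delta^{-d}Wp\lambda/K)=O(m/s)$. The cells are independent, and
each contributes $O(W\delta^{-d})$. By (P2), the count exceeds its mean by $m/s=g^d\delta^{-d}/s$ with
probability $\exp(-\Omega(g^d/(Ws)^2))$. This is $o(1)$ by \eqref{eq:g} and \eqref{eq:par}.
\end{proof}

The next lemma shows that these few clusters still cover a plate efficiently.

\begin{lemma}\label{lem:cover}
For every cell $Q$ and every $f\in\F_\delta$, we have $\E\,c(Q,f)=O(\nu\log K/K)$.
\end{lemma}
\begin{proof}
Use the clusters of all full boxes of the form $R(f,j,b)$, and add the points of the plate that they miss. The
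expected number of these clusters is
\[
  O(W/w)\cdot p\lambda/K=O(\nu\log K/K).
\]
It remains to count the missed points.

Fix a location $x\in\Pi(Q,f)$. For each $j$, let $R_j$ be the box $R(f,j,b)$ that contains $x$. We claim that,
with probability at least $1-2/K$, some $R_j$ contains exactly $K-1$ points of $X_Q$.

The slopes of two of the corresponding strips differ by at least $1/W$, so their intersection has volume at most
$w^2W$. Hence for $i\ne j$, the expected number of points in $R_i\cap R_j$ is at most $\lambda wW$. Let $U$ be the
union of these pairwise intersections. By \eqref{eq:par}, $U$ contains a point with probability at most
$wW^3\le1/K$.

The sets $R_j\setminus U$ are disjoint, so their numbers of points are independent Poisson variables. Their means
$\lambda_j$ satisfy
\[
  \lambda\ge\lambda_j\ge\lambda(1-wW^2)\ge\lambda\left(1-\tfrac1{2K}\right).
\]
Each of these variables therefore equals $K-1$ with probability at least $p(1-\frac1{2K})^{K-1}\ge p/2$. The
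probability that none does is at most $e^{-Wp/2}\le K^{-2}$. If one does and $U$ contains no point, then the
corresponding $R_j$ has exactly $K-1$ points. This proves the claim.

A point $x$ of $X_Q$ in the plate is missed exactly when no $R_j$ contains exactly $K-1$ \emph{other} points. The
plate has volume at most $18\delta$. By (P3) and the claim, the expected number of missed points is at most
$2B\cdot18\delta\cdot2/K=72\nu/K$.
\end{proof}

We need this bound for all queries at once. For a fixed vertical axis, call a hyperplane \emph{admissible} if it
is the graph of an affine function whose slopes (partial derivatives) lie in $[-2,2]$. If such a hyperplane $h$
meets $Q$, let $f_{Q,h}$ be its function in the local coordinates of $Q$. On the base,
\begin{equation}\label{eq:range}
  2-2d\le f_{Q,h}\le2d-1,
\end{equation}
so $[f_{Q,h}]_\delta\in\F_\delta$.

\begin{lemma}\label{lem:all}
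With high probability, for every vertical axis and every admissible hyperplane $h$,
\[
  \sum_{Q:\ Q\cap h\ne\emptyset}c\bigl(Q,[f_{Q,h}]_\delta\bigr)=O(T\log K/K).
\]
\end{lemma}
\begin{proof}
There are $O(m)$ plates, and each contains at most $36\nu$ points of $X$ in expectation. By (P1), with high
probability none contains more than $\nu\log^2n$ points. So it suffices to prove the bound with $c$ replaced by
$\min\{c,\nu\log^2n\}$.

Fix the axis and $h$. The sum has $O(g^{d-1})$ independent terms, and its mean is $O(T\log K/K)$ by
Lemma~\ref{lem:cover}. By (P2), it exceeds its mean by $T/K=g^{d-1}\nu/K$ with probability
\[
  \exp\left(-\Omega\left(\frac{g^{d-1}}{K^2\log^4n}\right)\right)=\exp(-n^{\Omega(1)}).
\]
The sum depends on $h$ only through the cells that $h$ meets and the rounded functions $[f_{Q,h}]_\delta$. These
are determined by the signs of $n^{O(1)}$ fixed affine functions of the $d$ coefficients of $h$. An arrangement of
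$n^{O(1)}$ hyperplanes in $\R^d$ has $n^{O(1)}$ faces, so a union bound finishes the proof.
\end{proof}

\subsection{Details of the Construction.}
From now on we assume that $P\subseteq X$, that the conclusions of Lemmas~\ref{lem:count} and~\ref{lem:all} hold,
and that no cell has more than $B\log^2n$ points. The last event also has high probability, by (P1). The scheme has
four types of generators.

\begin{enumerate}
\item \emph{Cubes.} For every dyadic subcube of the unit cube with side at least $1/g$, store its points of $P$.

\item \emph{Standard generators.} Split the points of $P$ in each cell into as few groups of size at most
$\lceil B\rceil$ as possible. Apply Fact~\ref{fact:mat} to each group, padded to size $\lceil B\rceil$, with storage
parameter $\delta^{-d}=(B/\nu)^d$. By \eqref{eq:delta}, this parameter is in the permitted range. With these
generators, the part of any simplex in one cell has disjoint cost $O(\nu\log^{O(1)}n)$.

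\item \emph{Layers.} Let $r_j=4^j\delta$. For every cell $Q$, every $j\ge0$ with $r_j\le d$, and all
$\varphi,\psi\in\F_{r_j}$ that differ by at most $32r_j$ on the base, store
\[
  \{x\in P\cap Q:\ \varphi(x')\le x_d<\psi(x')\}.
\]

\item \emph{Parts of clusters.} For every cluster $C$, store all subsets of $C\cap P$ if we are bounding the disjoint
cost. Otherwise, store all the sets $C\cap P\cap\sigma$, where $\sigma$ is a simplex.
\end{enumerate}

The layers are a uniform-grid analogue of the hierarchical cuttings of~\cite{Ch93,Mat93}. Da Fonseca and
Mount~\cite{FM} also discretize hyperplanes in their halfspace structure for uniformly distributed points. The gain
over $n/m^{1/d}$ comes from the fourth type.

\begin{lemma}\label{lem:storage}
The scheme has storage $O(m)$.
\end{lemma}
\begin{proof}
There are $O(g^d)=O(n)$ cubes. There are at most $g^d+n/B=2g^d$ groups, and each has $O(\delta^{-d})$ generators. In
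the third type, each $\varphi$ has $O(1)$ partners $\psi$, so a cell has $\sum_jO(r_j^{-d})=O(\delta^{-d})$ layers.
Recall that $g^d\delta^{-d}=m$.

Halfspaces cut at most $2K^d\le K^{d+1}$ different subsets from a set of at most $K$ points, so simplices cut at most
$K^{(d+1)^2}$. Thus in both cases a cluster contributes at most $s$ generators, and Lemma~\ref{lem:count} applies.
\end{proof}

\subsection{Answering a Query.}
Let $\sigma$ be a simplex with facet hyperplanes $h_0,\dots,h_d$. Any two of them meet in a $(d-2)$-flat. Call a cell
\emph{crossed} if it meets some $h_i$. A crossed cell is \emph{hard} if, in its local coordinates, it is within
distance $c_0$ of one of the flats $h_i\cap h_j$, where $c_0$ is a sufficiently large constant. The other crossed
cells are \emph{easy}. There are $O(g^{d-1})$ crossed cells and $O(g^{d-2})$ hard ones.

\subparagraph{Cells that are not crossed.}
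We use the maximal stored cubes that lie in $\sigma$ and meet no $h_i$. Such a cube is the whole unit cube, or its
parent meets some $h_i$. So their number is $\sum_{i\le\log g}O(2^{i(d-1)})=O(g^{d-1})=O(T/K)$.

\subparagraph{Hard cells.}
We use the standard generators. The total disjoint cost is
\[
  O(g^{d-2}\nu\log^{O(1)}n)=O(T\log^{O(1)}n/g)=O(T/K),
\]
by \eqref{eq:g} and because $K=O(\log n)$.

\subparagraph{Easy cells.}
In an easy cell, the query is a band of nearly constant thickness.

\begin{lemma}\label{lem:band}
Let $Q$ be an easy cell that meets $\sigma$. For some vertical axis,
\[
  \sigma\cap Q=\{x\in Q:\ f^-(x')\le x_d\le f^+(x')\},
\]
where $f^-$ and $f^+$ are affine with coefficients in $[-4d,4d]$, and $\gamma\le f^+-f^-\le2\gamma$ on the base for
some $0<\gamma\le4d$. Each of the two functions is either \emph{real}, meaning that it equals $f_{Q,h_i}$ for an
admissible $h_i$ that meets $Q$, or has its graph at vertical distance at least $1$ from $Q$.
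\end{lemma}
\begin{proof}
Let $h_i$ meet $Q$, and take as vertical an axis in which its normal has the largest absolute coordinate. Then its
slopes lie in $[-1,1]$. Suppose that $h_j$ also meets $Q$, and let $\theta$ be the angle between the two hyperplanes.
A point of $h_i\cap Q$ is within distance $\sqrt d$ of $h_j$, and at distance more than $c_0$ from $h_i\cap h_j$. So
$\sin\theta\le\sqrt d/c_0$. For large $c_0$, it follows that all facet hyperplanes meeting $Q$ are admissible.

Now let $h_i$ and $h_j$ be any two of them. The zero set of $f_{Q,h_i}-f_{Q,h_j}$ is the projection of $h_i\cap h_j$.
It is at distance at least $\sqrt d$ from the base, since otherwise the bounded slopes would put a point of
$h_i\cap h_j$ within distance $c_0$ of $Q$. The absolute value of an affine function is proportional to the distance
from its zero set, and the base has diameter at most $\sqrt d$. So on the base, $f_{Q,h_i}-f_{Q,h_j}$ has constant
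sign and varies by a factor of at most two.

Facets whose hyperplanes miss $Q$ impose no constraint in $Q$, because $Q$ meets $\sigma$. The functions of the other
facets are totally ordered on the base. Let $f^+$ be the lowest one that bounds $\sigma$ from above, and $f^-$ the
highest one that bounds it from below. If one of the two does not exist, define it by $f^+-f^-=2d$. The remaining
claims follow from \eqref{eq:range}.
\end{proof}

\begin{lemma}\label{lem:layers}
In the setting of Lemma~\ref{lem:band}, $P\cap\sigma\cap Q$ is the disjoint union of $O(\log(1/\delta))$ layers and a
remainder. The remainder lies in the plates $\Pi(Q,[f]_\delta)$ of the real functions $f\in\{f^-,f^+\}$.
\end{lemma}
\begin{proof}
If $\gamma<4\delta$, then $f^+$ is real and the whole band is within vertical distance $8\delta$ of its graph. So the
band lies in $\Pi(Q,[f^+]_\delta)$, and no layers are needed.

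Otherwise, let $J\ge0$ be the largest index with $4r_J\le\gamma$, so that $r_J\le d$. For $0\le j\le J$, put
\[
  f_j^+=[f^+-r_j]_{r_j},\qquad f_j^-=[f^-+r_j]_{r_j}.
\]
Both belong to $\F_{r_j}$. On the base, $f^+-f_j^+$ and $f_j^--f^-$ lie between $r_j/2$ and $3r_j/2$. Since
$r_{j+1}=4r_j$ and $4r_J\le\gamma$, we have
\[
  f^-<f_0^-<\dots<f_J^-<f_J^+<\dots<f_0^+<f^+
\]
on the base. The functions $f_j^\pm$ and $f_{j+1}^\pm$ lie in $\F_{r_j}$ and differ by at most $6r_j$. The two middle
functions differ by at most $2\gamma<32r_J$. So the points with $f_0^-(x')\le x_d<f_0^+(x')$ are partitioned into
$2J+1$ stored layers.

Every other point of the band is within vertical distance $3\delta/2<1$ of the graph of $f^-$ or $f^+$. That function
is then real, and the point lies in its plate.
\end{proof}

We have $\log(1/\delta)=O(\log\nu)=O(\nu/K)$, so the easy cells use $O(T/K)$ layers in total. To handle the remainders,
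cover each of the plates in Lemma~\ref{lem:layers} optimally by clusters and single points. Applying
Lemma~\ref{lem:all} to each facet hyperplane and each axis for which it is admissible, we see that these covers have
$O(T\log K/K)$ members in total.

To bound the cost, intersect each member with $P\cap\sigma$. Every nonempty intersection is a generator or a single
point, and together they cover the remainders. To bound the disjoint cost, assign each point of a remainder to one
member that contains it. The points assigned to a cluster form a generator, because in this case all subsets were
stored. The resulting sets are disjoint from each other and from the sets used earlier.

In both cases the query uses $O(T\log K/K)$ sets. Substituting \eqref{eq:K} and recalling Lemma~\ref{lem:storage}, we
obtain our second theorem.

\begin{theorem}\label{thm:upper}
Fix $d\ge3$ and $\varepsilon>0$. Let $n\le m\le n^{d-\varepsilon}$ and $\ell=\log(4m/n)$. With high probability, a random
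point set in $[0,1]^d$ has
\begin{enumerate}
\item[(i)] a scheme with storage $O(m)$ in which every simplex has cost
$O\bigl(n\log^2\ell\,/\,(m^{1/d}\ell)\bigr)$, and
\item[(ii)] a scheme with storage $O(m)$ in which every simplex has disjoint cost
$O\bigl(n\log\ell\,/\,(m^{1/d}\sqrt\ell)\bigr)$.
\end{enumerate}
In particular, in this range Theorem~\ref{thm:lower} is tight for random points and faithful idempotent semigroups, up
to a factor $O(\log^2\ell)$.
\end{theorem}

\end{document}
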